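\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\LT}[2]{L_{#1,#2}^{\mathrm{cl}}}
\newcommand{\slo}{\underline{\sigma}}
\newcommand{\shi}{\overline{\sigma}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Asymptotic shape optimization over open sets]{Asymptotic shape optimization for Riesz means of the Dirichlet Laplacian over arbitrary open sets}
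\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\ge2$ we study the shape optimization problem
\[
\sup\{\Tr(-\Delta_\Omega-\Lambda)_-^\gamma:\ \Omega\subset\R^n\text{ open},\ |\Omega|=1\}
\]
for the Dirichlet Laplacian, with no geometric restriction on $\Omega$. We prove that there is an exponent $\gamma_n<1$ such that for every $\gamma>\gamma_n$ almost maximizing sets converge in measure, up to translation, to a ball as $\Lambda\to\infty$. For $\gamma<\gamma_n$ they have no convergent subsequence, and $\gamma_n=0$ if and only if P\'olya's conjecture holds in $\R^n$. Sets minimizing the sum of the first $m$ eigenvalues also converge to a ball as $m\to\infty$. As part of the proof we show, for all open sets of finite measure, that Berezin's inequality extends to exponents below one and admits a remainder of the optimal order.
\end{abstract}

\maketitle

\section{Introduction and main results}

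\subsection{Introduction}
By the Faber--Krahn inequality, the ball has the smallest first Dirichlet eigenvalue among sets of given measure. When a cost functional involves many eigenvalues the optimal sets can rarely be identified, but one may ask whether they approach a definite shape as the number of eigenvalues grows. We study this question for Riesz means.

Let $n\geq2$ and let $\OO$ be the family of open subsets of $\R^n$ of finite measure. For $\Omega\in\OO$ the Dirichlet Laplacian $-\Delta_\Omega$, with form domain $H^1_0(\Omega)$, has eigenvalues $0<\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots$, counted with multiplicity. Its \emph{Riesz means} are
\[
\Tr(-\Delta_\Omega-\Lambda)_-^\gamma=\sum_{k:\,\lambda_k(\Omega)<\Lambda}(\Lambda-\lambda_k(\Omega))^\gamma,\qquad \gamma,\Lambda\ge0,
\]
and the problem we consider is
\begin{equation}\label{eq:problem}
M_\gamma(\Lambda):=\sup\{\Tr(-\Delta_\Omega-\Lambda)_-^\gamma:\ \Omega\in\OO,\ |\Omega|=1\}.
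\end{equation}

For $\gamma>0$ and a fixed bounded Lipschitz set one has \cite[Theorem~1.1]{FLinv}
\begin{equation}\label{eq:weyl}
\Tr(-\Delta_\Omega-\Lambda)_-^\gamma=\LT\gamma n|\Omega|\Lambda^{\gamma+n/2}-\tfrac14\LT\gamma{n-1}|\partial\Omega|\Lambda^{\gamma+(n-1)/2}+o(\Lambda^{\gamma+(n-1)/2})
\end{equation}
as $\Lambda\to\infty$, where $\LT\gamma n=(4\pi)^{-n/2}\Gamma(\gamma+1)/\Gamma(\gamma+1+n/2)$. In view of the isoperimetric inequality one expects maximizers of \eqref{eq:problem} to approach $B$, the ball of unit measure centred at the origin. The difficulty is that \eqref{eq:weyl} is not uniform in $\Omega$, and a maximizer could have structure on the scale $\Lambda^{-1/2}$.

Larson \cite{Larson} proved convergence to a perimeter minimizer for $\gamma\ge1$ within certain classes of convex domains, and asked whether convexity can be dropped. The question is recorded as open by Frank and Larson in \cite{FLrev}. We answer it for all $\gamma\ge1$ and for a range of exponents below one.

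\subsection{Main results}
The inequality of Berezin and Li--Yau \cite{Berezin,LiYau} states that for $\gamma\geq1$
\begin{equation}\label{eq:berezin}
\Tr(-\Delta_\Omega-\Lambda)_-^\gamma\le\LT\gamma n|\Omega|\Lambda^{\gamma+n/2}\qquad\text{for all }\Omega\in\OO,\ \Lambda\ge0.
\end{equation}
By the Aizenman--Lieb identity (see \eqref{eq:AL}) and continuity in $\gamma$, the exponents $\gamma\geq0$ for which \eqref{eq:berezin} holds form an interval $[\gamma_n,\infty)$. This defines the \emph{critical exponent} $\gamma_n\in[0,1]$. P\'olya's conjecture \cite{Polya} for the Dirichlet Laplacian in $\R^n$ is the assertion that $\gamma_n=0$.

Given $\gamma$ and a sequence $\Lambda_j\to\infty$, we call a sequence of open sets $\Omega_j$ of unit measure \emph{asymptotically maximizing} if
\[
\Tr(-\Delta_{\Omega_j}-\Lambda_j)_-^\gamma= M_\gamma(\Lambda_j)+o(\Lambda_j^{\gamma+(n-1)/2})\qquad\text{as }j\to\infty.
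\]

\begin{theorem}\label{thm:main}
Let $n\ge2$. Then $\gamma_n<1$, and every asymptotically maximizing sequence $\{\Omega_j\}_{j\geq1}$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\gamma>\gamma_n$, in particular if $\gamma\ge1$, then there are $x_j\in\R^n$ such that
\[
\lim_{j\to\infty}|\Omega_j\sd(x_j+B)|=0.
\]
\item If\/ $0\le\gamma<\gamma_n$, then no subsequence of $\{\one_{\Omega_j}\}_{j\geq1}$ converges in $L^1(\R^n)$, even after translations.
\end{enumerate}
\end{theorem}

Thus the range in (i) is optimal, except possibly for its endpoint. In particular, convergence to a ball holds for every $\gamma>0$ if and only if P\'olya's conjecture is true in $\R^n$.

We also obtain a two-term expansion of the supremum.

\begin{theorem}\label{thm:value}
For $\gamma>\gamma_n$ there is a constant $0<\sigma_{\gamma,n}\le\frac14\LT\gamma{n-1}$ such that, as $\Lambda\to\infty$,
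\[
M_\gamma(\Lambda)=\LT\gamma n\Lambda^{\gamma+n/2}-\sigma_{\gamma,n}|\partial B|\Lambda^{\gamma+(n-1)/2}+o(\Lambda^{\gamma+(n-1)/2}).
\]
If $\gamma\ge3/2$, then $\sigma_{\gamma,n}=\frac14\LT\gamma{n-1}$.
\end{theorem}

The corresponding statements for sums of eigenvalues are in Theorem~\ref{thm:sums}. Compactness comes from the following inequality. By \eqref{eq:weyl} its remainder has the optimal order in $\Lambda$.

\begin{theorem}\label{thm:berezin}
For $\gamma>\gamma_n$ there is $c=c(\gamma,n)>0$ such that, for all $\Omega\in\OO$ and $\Lambda>0$,
\[
\Tr(-\Delta_\Omega-\Lambda)_-^\gamma\le\Bigl(\LT\gamma n|\Omega|-c\sup_{|h|\le\Lambda^{-1/2}}|\Omega\sd(\Omega+h)|\Bigr)\Lambda^{\gamma+n/2}.
\]
If $\Lambda\ge|\Omega|^{-2/n}$, then also
\[
\Tr(-\Delta_\Omega-\Lambda)_-^\gamma\le\LT\gamma n|\Omega|\Lambda^{\gamma+n/2}-c\,|\Omega|^{(n-1)/n}\Lambda^{\gamma+(n-1)/2}.
\]
\end{theorem}

For $\gamma\geq1$ exact maximizers exist in the larger class of quasi-open sets (see \cite{Bucur,MP} and \cite[Section~1.3]{Larson}), and our results apply to them. Indeed, a quasi-open set of unit measure lies in an open set of measure at most $1+\eta$. After rescaling the latter to unit measure, its eigenvalues exceed those of the former by at most the factor $(1+\eta)^{2/n}$, and the symmetric difference of the two sets tends to zero with $\eta$. So the two suprema agree, and quasi-open maximizers are close in measure to an asymptotically maximizing sequence.

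Convergence in measure cannot be replaced by Hausdorff convergence in Theorem~\ref{thm:main}, since a sequence remains asymptotically maximizing if one adds a sufficiently small, distant ball and rescales.

\subsection{Related results and further questions}
Asymptotically optimal shapes for a single eigenvalue were found by Antunes and Freitas among rectangles \cite{AF}, and by Bucur and Freitas in the plane under a perimeter constraint \cite{BF}. Freitas \cite{Freitas} studied sums of eigenvalues. He obtained convergence to a ball under a perimeter constraint, and the leading term of the infimum under a measure constraint.

The closest results to ours are those of Frank and Larson. They extended the theorems of \cite{Larson} to the class of all convex sets, first for $\gamma\ge1$ \cite{FLcrelle}, and then for $\gamma>0$ if $n=2$ and a range containing $\gamma\ge1/2$ if $n\geq3$ \cite{FLcpam}. In \cite{FLcpam} they introduced the critical exponent for convex sets, proved that it is less than one, and related it to two-term inequalities. In \cite{FLrev} they proved a dichotomy like that of Theorem~\ref{thm:main} for disjoint unions of convex sets. Our formulation is modelled on theirs. Their proofs use a version of \eqref{eq:weyl} that is uniform over convex sets, which is unavailable here.

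There are many improvements of \eqref{eq:berezin} for $\gamma\geq1$. For $\gamma\ge3/2$, remainders of the correct order follow from the operator-valued Lieb--Thirring inequality \cite{LW,Weidl,GLW}. For $\gamma=1$ remainders of the correct or almost correct order were known under geometric assumptions \cite{KVW,FLcrelle,Larson}. For general sets, the best remainders that we know of for the sum of the first $m$ eigenvalues are of order $m$ \cite{Melas,WX}; see also \cite{FLP}. Corollary~\ref{cor:liyau} below gives the optimal order $m^{1+1/n}$. Tang and Wang \cite{TW} have recently proved P\'olya's conjecture for simply connected planar domains. To our knowledge, \eqref{eq:berezin} was not known on all of $\OO$ for any $\gamma<1$.

Our proof treats the deficit in \eqref{eq:berezin} as an interface energy. Its surface tension is defined by minimizing over all microscopic shapes of the boundary. It is positive by Theorem~\ref{thm:berezin} and independent of direction by rotation invariance, and this identifies the ball even when the value of the surface tension is unknown. The cell problem and the cutting and pasting follow the pattern familiar from phase transitions and the Wulff construction \cite{AB,BIV}. Loss of mass is excluded by strict subadditivity, as in \cite{Lions}.

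Several questions remain open. We do not determine $\gamma_n$, and we do not treat $\gamma=\gamma_n$. We expect that $\sigma_{\gamma,n}=\frac14\LT\gamma{n-1}$ also for $1\le\gamma<3/2$, but have not proved it. Nor do we know whether exact maximizers converge in a stronger topology.

\subsection{Structure of the paper}
Section~\ref{sec:prel} collects geometric and spectral tools and contains the proof of Theorem~\ref{thm:berezin}. In Section~\ref{sec:critical} we show that $\gamma_n<1$ and prove Theorem~\ref{thm:main}(ii). In Section~\ref{sec:conv} we derive Theorems~\ref{thm:main}(i) and~\ref{thm:value} from a one-sided asymptotic bound, Proposition~\ref{prop:liminf}. Sums of eigenvalues are treated in Section~\ref{sec:sums}. The proof of Proposition~\ref{prop:liminf} occupies Section~\ref{sec:asymp}.

\section{Notation and preliminaries}\label{sec:prel}

Throughout, $\theta:=(n-1)/n$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on the dimension and the Riesz exponents involved. We write $B_r(x)$ for an open ball and $S^r:=\{x:\dist(x,S)<r\}$ for an outer parallel set. If $Q$ is an open cube, $Q(t)$ is its dilate by the factor $t$ about its centre. The Fourier transform is unitary. Convergence of sets in $L^1$ or $L^1_{\rm loc}$ refers to their characteristic functions.

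\subsection{Preliminary geometry}
As a substitute for the perimeter of $\Omega\in\OO$ we use
\[
p(\Omega):=\sup_{|h|\le1}|\Omega\sd(\Omega+h)|.
\]
The triangle inequality and scaling give
\begin{equation}\label{eq:p}
|\Omega\sd(\Omega+h)|\le\lceil|h|\rceil\,p(\Omega),\qquad t^np(\Omega)\le p(t\Omega)\le2p(\Omega)\quad(0<t\le1).
\end{equation}
Since $\int|\Omega\cap(\Omega+h)|\,dh=|\Omega|^2$, the centred ball of measure $2|\Omega|$ contains an $h$ with $|\Omega\cap(\Omega+h)|\le|\Omega|/2$. For this $h$ we have $|\Omega\sd(\Omega+h)|\ge|\Omega|$, so \eqref{eq:p} yields
\begin{equation}\label{eq:iso}
p(\Omega)\ge c\min\{|\Omega|,|\Omega|^\theta\}.
\end{equation}

\begin{lemma}\label{lem:grid}
Let $\Omega\in\OO$ and $s\ge1$. Consider a grid of closed cubes of side $s$, and let $A$ be the interior of the union of those cubes $Q$ for which $|\Omega\cap Q|\ge|Q|/2$. Then $|\Omega\sd A|\le Cs\,p(\Omega)$, and $\partial A$ consists of at most $Cs^{1-n}p(\Omega)$ faces of the grid.
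\end{lemma}

\begin{proof}
Let $v_Q=|\Omega\cap Q|/|Q|$. Since $\min\{v,1-v\}\le2v(1-v)$ on $[0,1]$,
\begin{align*}
|\Omega\sd A|=s^n\sum_Q\min\{v_Q,1-v_Q\}&\le s^{-n}\sum_Q\iint_{Q\times Q}|\one_\Omega(x)-\one_\Omega(y)|\,dx\,dy\\
&\le s^{-n}\int_{[-s,s]^n}|\Omega\sd(\Omega+h)|\,dh\le Cs\,p(\Omega).
\end{align*}
The number of faces of $\partial A$ orthogonal to the coordinate vector $e_i$ is $s^{-n}|A\sd(A+se_i)|$. This is at most $s^{-n}(2|\Omega\sd A|+|\Omega\sd(\Omega+se_i)|)\le Cs^{1-n}p(\Omega)$.
\end{proof}

For sets of finite perimeter we refer to \cite{Maggi}. We denote the perimeter of $E$ by $\Per(E)$ and its reduced boundary by $\partial^*E$. An open half-space \emph{bisects} a cube if its boundary passes through the centre and is parallel to a face. The next approximation lemma is of a standard type.

\begin{lemma}\label{lem:approx}
Let $E$ have finite perimeter and $0<|E|<\infty$, and let $0<\delta<1/4$. There are a bounded open set $G$ and finitely many open cubes $Q_i$ with disjoint closures, sides $s_i$ and bisecting half-spaces $H_i$, such that
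\begin{enumerate}[label=\textup{(\alph*)}]
\item $G\cap Q_i=H_i\cap Q_i$ and $|(E\sd G)\cap Q_i|\le C\delta^2s_i^n$;
\item $|\sum_is_i^{n-1}-\Per(E)|\le C\delta$ and $\HH(\partial G\setminus\bigcup_iQ_i)\le C\delta$;
\item $\partial G$ is contained in finitely many compact Lipschitz hypersurfaces.
\end{enumerate}
Here $C$ depends only on $n$ and $\Per(E)$.
\end{lemma}

\begin{proof}
Let $\nu$ be the restriction of $\HH$ to $\partial^*E$. By De Giorgi's blow-up theorem \cite[Chapter~15]{Maggi}, for each $x\in\partial^*E$ there is a half-space $H$ such that every cube $\tilde Q$ centred at $x$, bisected by $H$ and of sufficiently small side $\tilde s$ satisfies
\[
|(E\sd H)\cap\tilde Q|<\delta^2\tilde s^{\,n},\qquad
(1-\delta)^n\tilde s^{\,n-1}\le\nu(\tilde Q(1-\delta))\le\nu\bigl(\overline{\tilde Q}\bigr)\le(1+\delta)\tilde s^{\,n-1}.
\]
By Vitali's theorem for Hausdorff measure \cite[Theorem~1.10]{Falconer}, there are finitely many such cubes $\tilde Q_i$ whose closures are disjoint and cover all but $\delta$ of the mass of $\nu$. It follows that $|\sum_i\tilde s_i^{\,n-1}-\Per(E)|\le C\delta$, and that the open set $O=\bigcup_i\tilde Q_i(1-\delta)$ satisfies $\nu(\R^n\setminus O)\le C\delta$.

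The set $E$ is an $L^1$-limit of bounded smooth open sets whose perimeters converge to $\Per(E)$ \cite[Chapter~13]{Maggi}. By lower semicontinuity of the perimeter in $O$, one of these sets, say $A$, satisfies
\[
\HH(\partial A\setminus O)\le C\delta,\qquad|(A\sd H_i)\cap\tilde Q_i|<\delta^2\tilde s_i^{\,n}\quad\text{for all }i.
\]
By Fubini's theorem there are $t_i\in(1-\delta,1)$ such that the cubes $Q_i=\tilde Q_i(t_i)$ satisfy $\HH((A\sd H_i)\cap\partial Q_i)\le2\delta\tilde s_i^{\,n-1}$. Let $G$ be the interior of $(A\setminus\bigcup_iQ_i)\cup\bigcup_i(H_i\cap Q_i)$. Then
\[
\partial G\setminus\bigcup_iQ_i\subset(\partial A\setminus O)\cup\bigcup_i\Bigl(\partial Q_i\cap\bigl((A\sd H_i)\cup\partial H_i\bigr)\Bigr),
\]
and (a)--(c) follow.
\end{proof}

\subsection{Weyl asymptotics and the deficit}
For $\Omega\in\OO$ define
\[
D_\gamma(\Omega,\Lambda):=\LT\gamma n|\Omega|\Lambda^{\gamma+n/2}-\Tr(-\Delta_\Omega-\Lambda)_-^\gamma,\qquad D_\gamma(\Omega):=D_\gamma(\Omega,1),
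\]
and let $d_\gamma(V):=\inf\{D_\gamma(\Omega):\Omega\in\OO,\ |\Omega|=V\}$. By scaling,
\begin{equation}\label{eq:scaling}
D_\gamma(\Omega,\Lambda)=\Lambda^\gamma D_\gamma(\sqrt\Lambda\,\Omega),\qquad M_\gamma(\Lambda)=\LT\gamma n\Lambda^{\gamma+n/2}-\Lambda^\gamma d_\gamma(\Lambda^{n/2}).
\end{equation}
Since $\lambda_k(\Omega\cap B_R(0))\to\lambda_k(\Omega)$ as $R\to\infty$, the infimum $d_\gamma(V)$ can be taken over bounded sets.

For $0\le\beta<\gamma$ the Aizenman--Lieb identity \cite{AL} reads
\begin{equation}\label{eq:AL}
D_\gamma(\Omega,\Lambda)=b_{\beta,\gamma}\int_0^\Lambda(\Lambda-\mu)^{\gamma-\beta-1}D_\beta(\Omega,\mu)\,d\mu,\qquad b_{\beta,\gamma}=\frac{\Gamma(\gamma+1)}{\Gamma(\beta+1)\Gamma(\gamma-\beta)}.
\end{equation}
By lattice point counting, a cube $Q$ of side $l$ has at least $\LT0n(l\sqrt\mu-\pi\sqrt n)_+^n$ eigenvalues below $\mu$. Hence $D_\gamma(Q)\le C|Q|^\theta$ for all cubes and all $\gamma\geq0$. The deficit is additive over disjoint open sets, so adding a cube to $\Omega$ gives
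\begin{equation}\label{eq:addcube}
d_\gamma(V)\le D_\gamma(\Omega)+C(V-|\Omega|)^\theta\qquad\text{if $\Omega$ is bounded and }|\Omega|\le V.
\end{equation}

For a rapidly decaying function $f$ on $[0,\infty)$ we similarly put
\[
D[f](\Omega):=\ell(f)|\Omega|-\Tr f(-\Delta_\Omega),\qquad\ell(f):=(2\pi)^{-n}\int_{\R^n}f(|\xi|^2)\,d\xi.
\]
If $f$ is smooth with rapidly decaying derivatives, this is related to Riesz means by
\begin{equation}\label{eq:taylor}
f(\lambda)=\frac{(-1)^{k+1}}{k!}\int_\lambda^\infty f^{(k+1)}(\mu)(\mu-\lambda)^k\,d\mu,\qquad k=0,1,2,\dots
\end{equation}

Besides \eqref{eq:weyl}, we use three known spectral results. The first is a pointwise Weyl law for the integral kernel.

\begin{lemma}[{\cite[Theorem~2.1 and Proposition~2.2]{FLinv}}]\label{lem:pointwise}
For $\gamma\ge0$, $\Lambda>0$, $\Omega\in\OO$ and $x\in\Omega$,
\[
\bigl|(-\Delta_\Omega-\Lambda)_-^\gamma(x,x)-\LT\gamma n\Lambda^{\gamma+n/2}\bigr|\le C\Lambda^{\gamma+n/2}\min\bigl\{1,(\sqrt\Lambda\,\dist(x,\Omega^c))^{-1-\gamma}\bigr\}.
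\]
\end{lemma}

\begin{lemma}[\cite{HS,HH}]\label{lem:HS}
For $\Omega\in\OO$ the function $\Lambda\mapsto\Lambda^{-2-n/2}\Tr(-\Delta_\Omega-\Lambda)_-^2$ is nondecreasing. Equivalently, $\Lambda\mapsto\Lambda^{-2-n/2}D_2(\Omega,\Lambda)$ is nonincreasing.
\end{lemma}

Lemma~\ref{lem:HS} is usually stated for bounded domains. It extends to $\OO$ by additivity and exhaustion. The third result is a consequence of the operator-valued Lieb--Thirring inequality of \cite{LW}.

\begin{lemma}[\cite{Weidl,GLW}]\label{lem:slice}
Let $\gamma\ge3/2$ and let $\Omega$ be bounded and open. Then
\[
\Tr(-\Delta_\Omega-1)_-^\gamma\le\LT\gamma{n-1}\int_{\R^{n-1}}\sum_I\sum_{k\ge1}\Bigl(1-\frac{\pi^2k^2}{|I|^2}\Bigr)_+^{\gamma+(n-1)/2}dx',
\]
where $I$ runs over the components of $\{t\in\R:(x',t)\in\Omega\}$.
\end{lemma}

\subsection{A two-term Berezin inequality}
We begin with $\gamma=1$. As in \cite{FLP}, we keep the two terms that are discarded in the usual proof of \eqref{eq:berezin}. They control the high frequencies of $\one_\Omega$, which in turn control $p(\Omega)$. For related Fourier descriptions of the perimeter see \cite{Hernandez,BG}.

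\begin{lemma}\label{lem:coercive}
For all $\Omega\in\OO$ we have $D_1(\Omega)\ge c\,p(\Omega)$.
\end{lemma}

\begin{proof}
Let $\{u_k\}$ be an orthonormal basis of eigenfunctions, extended by zero. We have $\sum_k|\hat u_k(\xi)|^2=(2\pi)^{-n}|\Omega|$ and $1-\lambda_k=\int(1-|\xi|^2)|\hat u_k|^2\,d\xi$. Therefore
\[
D_1(\Omega)=\sum_{\lambda_k<1}\int(|\xi|^2-1)_+|\hat u_k|^2\,d\xi+\sum_{\lambda_k\ge1}\int(1-|\xi|^2)_+|\hat u_k|^2\,d\xi.
\]
In $L^2(\R^n)$ let $\Pi$ be the projection onto the span of $\{u_k:\lambda_k<1\}$. Let $\Pi_<$ and $\Pi_>$ be the projections onto the frequencies $|\xi|<1/2$ and $|\xi|>2$. In terms of Hilbert--Schmidt norms we obtain
\[
D_1(\Omega)\ge3\|\Pi_>\Pi\|_{\rm HS}^2+\tfrac34\|(\one_\Omega-\Pi)\Pi_<\|_{\rm HS}^2.
\]
Since $\Pi_>\one_\Omega\Pi_<=\Pi_>\Pi\,\Pi_<+\Pi_>(\one_\Omega-\Pi)\Pi_<$, it follows that
\begin{equation}\label{eq:tail}
3D_1(\Omega)\ge\|\Pi_>\one_\Omega\Pi_<\|_{\rm HS}^2=\int_{|\eta|<1/2}\int_{|\xi|>2}|\hat\one_\Omega(\xi-\eta)|^2\,\frac{d\xi\,d\eta}{(2\pi)^n}\ge c\int_{|\xi|>3}|\hat\one_\Omega|^2\,d\xi.
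\end{equation}

Now fix $|h|\le1/3$ and put $a_\pm(x)=\one_\Omega(x\pm h)-\one_\Omega(x)$. Both functions are nonpositive on $\Omega$ and nonnegative on its complement, so $(a_++a_-)^2\ge a_+^2+a_-^2$. With $w(\xi)=2-2\cos(h\cdot\xi)$, Plancherel's theorem turns this into $\int w^2|\hat\one_\Omega|^2\ge2\int w|\hat\one_\Omega|^2$. Since $0\le w\le4$ everywhere and $w\le1$ for $|\xi|\le3$,
\[
|\Omega\sd(\Omega+h)|=\int w|\hat\one_\Omega|^2\,d\xi\le\int w(w-1)|\hat\one_\Omega|^2\,d\xi\le12\int_{|\xi|>3}|\hat\one_\Omega|^2\,d\xi.
\]
By the triangle inequality $p(\Omega)\le36\int_{|\xi|>3}|\hat\one_\Omega|^2\,d\xi$, and \eqref{eq:tail} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:berezin}]
Let $\beta=\gamma_n$, so that $\beta\le1$ and $D_\beta\ge0$. Two applications of \eqref{eq:AL} give
\begin{equation}\label{eq:dom}
D_2(\Omega,\tfrac12)\le C\int_0^{1/2}D_\beta(\Omega,\mu)\,d\mu\le CD_\gamma(\Omega,\Lambda)\qquad\text{for }\tfrac34\le\Lambda\le1.
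\end{equation}
On the other hand, Lemma~\ref{lem:coercive}, \eqref{eq:scaling} and \eqref{eq:p} give
\[
D_2(\Omega,\tfrac12)=2\int_0^{1/2}\mu D_1(\sqrt\mu\,\Omega)\,d\mu\ge c\,p(\Omega).
\]
Hence $D_\gamma(\Omega)\ge c\,p(\Omega)$. The theorem follows from this by \eqref{eq:scaling} and \eqref{eq:iso}.
\end{proof}

\section{The critical exponent}\label{sec:critical}

To go below $\gamma=1$ we show that $p(\Omega)$ also bounds any possible violation of \eqref{eq:berezin}. One cannot simply integrate Lemma~\ref{lem:pointwise} over $\Omega$, because $\Omega$ may contain many small holes. We therefore decompose the Riesz mean dyadically and fill in holes at a scale adapted to each piece.

\begin{lemma}\label{lem:violation}
Let $\theta<\beta<1$. Then $D_\beta(\Omega)\ge-Cp(\Omega)$ for all $\Omega\in\OO$.
\end{lemma}

\begin{proof}
Choose $0\le\chi\in C_c^\infty((\frac12,2))$ with $\sum_T\chi(Tt)=1$ for $0<t\le1$, where $T$ runs over $1,2,4,\dots$. For $\lambda\ge0$ we have $(1-\lambda)_+^\beta=\sum_Tf_T(\lambda)$, where
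\[
f_T(\lambda)=\beta\int_0^{(1-\lambda)_+}t^{\beta-1}\chi(Tt)\,dt.
\]
Each $f_T$ is smooth, nonnegative and nonincreasing, and it vanishes on $[1,\infty)$. Moreover $\int_0^1|f_T^{(k+1)}|\le C_kT^{k-\beta}$, and in particular $\ell(f_T)\le CT^{-\beta}$. Apply \eqref{eq:taylor} and Lemma~\ref{lem:pointwise} with the exponents $k=0$ and $k=n$. For every $U\in\OO$ and $x\in U$ this gives
\begin{equation}\label{eq:fT}
|f_T(-\Delta_U)(x,x)-\ell(f_T)|\le CT^{-\beta}w_T(\dist(x,U^c)),\qquad w_T(r):=\min\{1,r^{-1},T^nr^{-n-1}\}.
\end{equation}

Let $A$ be the set from Lemma~\ref{lem:grid} with $s=T^\theta$, and take $U=\Omega\cup A$. If $\Phi$ is a face of the grid with centre $z$, then $\dist(x,\Phi)\ge|x-z|/2$ whenever $|x-z|\ge\sqrt n\,s$. As $n\ge2$,
\[
\int_{\R^n}w_T(\dist(x,\Phi))\,dx\le Cs^n+\int_{\R^n}w_T(|x|/2)\,dx\le C(s^n+T^{n-1})\le Cs^n.
\]
For $x\in A$ we have $\dist(x,U^c)\ge\dist(x,\partial A)$. Summing over the faces of $\partial A$ and using Lemma~\ref{lem:grid}, we find
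\[
\int_Uw_T(\dist(x,U^c))\,dx\le|\Omega\setminus A|+Cs^{1-n}p(\Omega)\,s^n\le Cs\,p(\Omega).
\]
Since $f_T$ is nonincreasing, domain monotonicity and \eqref{eq:fT} yield
\[
\Tr f_T(-\Delta_\Omega)\le\Tr f_T(-\Delta_U)\le\ell(f_T)\bigl(|\Omega|+|A\setminus\Omega|\bigr)+CT^{-\beta}s\,p(\Omega).
\]
Thus $D[f_T](\Omega)\ge-CT^{\theta-\beta}p(\Omega)$. The sum over $T$ converges because $\beta>\theta$.
\end{proof}

\begin{proof}[Proof that $\gamma_n<1$]
Fix $\beta\in(\theta,1)$. By Lemma~\ref{lem:violation}, \eqref{eq:scaling} and \eqref{eq:p}, we have $D_\beta(\Omega,\mu)\ge-Cp(\Omega)$ for $0<\mu\le1$. For $\beta<\gamma<1$, identity \eqref{eq:AL} gives
\begin{align*}
\frac{D_\gamma(\Omega)}{b_{\beta,\gamma}}&=\frac{D_1(\Omega)}{b_{\beta,1}}+\int_0^1\bigl[(1-\mu)^{\gamma-\beta-1}-(1-\mu)^{-\beta}\bigr]D_\beta(\Omega,\mu)\,d\mu\\
&\ge\Bigl(c-C\Bigl(\frac1{\gamma-\beta}-\frac1{1-\beta}\Bigr)\Bigr)p(\Omega).
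\end{align*}
Here we used Lemma~\ref{lem:coercive} and the fact that the square bracket is nonnegative. The constants depend only on $n$ and $\beta$. Hence there is a $\gamma<1$ such that $D_\gamma\ge0$ on $\OO$, and by scaling \eqref{eq:berezin} holds for this $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
Since $\gamma<\gamma_n$, there is a bounded open set $\omega$ with $D_\gamma(\omega)<0$. As in \cite{FLrev}, we use disjoint copies of $\omega$ as competitors. By \eqref{eq:addcube} there is an $a>0$ such that $d_\gamma(V)\le-aV$ for large $V$. Hence
\begin{equation}\label{eq:excess}
\liminf_{j\to\infty}\Lambda_j^{-\gamma-n/2}\Tr(-\Delta_{\Omega_j}-\Lambda_j)_-^\gamma\ge\LT\gamma n+a.
\end{equation}
Suppose that $\Omega_j\to E$ in $L^1$, after translations and along a subsequence. Let $U\supset E$ be open with $|U|<1+\eps$, and put $U_j=\Omega_j\cup U$. By Lemma~\ref{lem:pointwise} the functions $\Lambda_j^{-\gamma-n/2}(-\Delta_{U_j}-\Lambda_j)_-^\gamma(x,x)$ are uniformly bounded and tend to $\LT\gamma n$ at each point of $U$. Also $|U_j\setminus U|\to0$. By domain monotonicity and dominated convergence, the left-hand side of \eqref{eq:excess} is at most $(1+\eps)\LT\gamma n$. For small $\eps$ this is a contradiction.
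\end{proof}

\section{Convergence of maximizers}\label{sec:conv}

Fix $\gamma>\gamma_n$ and put
\[
\slo:=\liminf_{V\to\infty}\frac{d_\gamma(V)}{|\partial B|V^\theta},\qquad\shi:=\limsup_{V\to\infty}\frac{d_\gamma(V)}{|\partial B|V^\theta}.
\]
Theorem~\ref{thm:berezin} and the expansion \eqref{eq:weyl} for the ball show that
\begin{equation}\label{eq:sigmas}
0<\slo\le\shi\le\tfrac14\LT\gamma{n-1}.
\end{equation}
The following proposition, proved in Section~\ref{sec:asymp}, takes the place of a uniform version of \eqref{eq:weyl}. Its last term accounts for measure that escapes to infinity.

\begin{proposition}\label{prop:liminf}
Let $\gamma>\gamma_n$ and $R_j\to\infty$. Let $E_j$ be open sets of unit measure which converge in $L^1_{\rm loc}$ to a set $E$ of finite perimeter and positive measure. Then
\[
\liminf_{j\to\infty}R_j^{1-n}D_\gamma(R_jE_j)\ge\shi\Per(E)+\slo\,|\partial B|(1-|E|)^\theta.
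\]
If $\gamma\ge3/2$, the same inequality holds with $\frac14\LT\gamma{n-1}$ in place of $\shi$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main}\textup{(i)} and~\ref{thm:value}]
Consider any $R_j\to\infty$ and any open sets $E_j$ of unit measure such that
\begin{equation}\label{eq:minseq}
\lim_{j\to\infty}R_j^{1-n}D_\gamma(R_jE_j)=\slo\,|\partial B|.
\end{equation}
Such sequences exist by the definition of $\slo$. Theorem~\ref{thm:berezin} gives $p(R_jE_j)\le CR_j^{n-1}$ for large $j$.

Apply Lemma~\ref{lem:grid} to $R_jE_j$ with $s=\delta R_j$. If $\delta>0$ is small and fixed, then $|R_jE_j\sd A|\le C\delta R_j^n<|R_jE_j|$, so $A$ is not empty. After a translation we may therefore assume that $|E_j\cap(0,\delta)^n|\ge\delta^n/2$.

Next apply the lemma with $s=1$. After rescaling we obtain sets of uniformly bounded perimeter which differ from $E_j$ by measure $O(R_j^{-1})$. By compactness in $BV$, a subsequence of $\{E_j\}$ converges in $L^1_{\rm loc}$ to a set $E$ of finite perimeter, and $v:=|E|\in(0,1]$.

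Proposition~\ref{prop:liminf} and the isoperimetric inequality now give
\[
\slo\ge\shi\,\frac{\Per(E)}{|\partial B|}+\slo(1-v)^\theta\ge\slo\bigl(v^\theta+(1-v)^\theta\bigr).
\]
Since $\slo>0$ and $v^\theta+(1-v)^\theta>1$ for $0<v<1$, we conclude that $v=1$, that $\shi=\slo$, and that $\Per(E)=|\partial B|$. Thus $E$ is a translate of $B$ up to a null set. As $|E_j|=|E|$, the convergence takes place in $L^1(\R^n)$. If $\gamma\ge3/2$, the last statement of Proposition~\ref{prop:liminf} also gives $\slo\ge\frac14\LT\gamma{n-1}$.

In view of \eqref{eq:scaling} and \eqref{eq:sigmas}, this proves Theorem~\ref{thm:value} with $\sigma_{\gamma,n}=\slo=\shi$. It follows that every asymptotically maximizing sequence satisfies \eqref{eq:minseq} with $E_j=\Omega_j$ and $R_j=\sqrt{\Lambda_j}$. Hence each of its subsequences has a further subsequence along which $\inf_x|\Omega_j\sd(x+B)|\to0$. This proves Theorem~\ref{thm:main}(i).
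\end{proof}

\section{Sums of eigenvalues}\label{sec:sums}

We turn to the problem
\[
S_m:=\inf\Bigl\{\sum_{k=1}^m\lambda_k(\Omega):\ \Omega\in\OO,\ |\Omega|=1\Bigr\}.
\]
Let $\Lambda_m:=(m/\LT0n)^{2/n}$. The function $\Lambda\mapsto m\Lambda-\LT1n\Lambda^{1+n/2}$ has its maximum at $\Lambda_m$, with value $W_m:=\frac n{n+2}m\Lambda_m$.

\begin{theorem}\label{thm:sums}
As $m\to\infty$,
\[
S_m=W_m+\sigma_{1,n}|\partial B|\Lambda_m^{(n+1)/2}+o(m^{1+1/n}).
\]
If $\Omega_m$ are open sets of unit measure with $\sum_{k\le m}\lambda_k(\Omega_m)=S_m+o(m^{1+1/n})$, then $\inf_x|\Omega_m\sd(x+B)|\to0$.
\end{theorem}

As in the introduction, the conclusion extends to exact minimizers among quasi-open sets. The link with Riesz means is the elementary inequality
\begin{equation}\label{eq:legendre}
\sum_{k=1}^m\lambda_k(\Omega)\ge m\Lambda-\Tr(-\Delta_\Omega-\Lambda)_-,\qquad\text{with equality for }\Lambda=\lambda_m(\Omega).
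\end{equation}
For $|\Omega|=1$ and $\Lambda=\Lambda_m$ it becomes
\begin{equation}\label{eq:legendre2}
\sum_{k=1}^m\lambda_k(\Omega)\ge W_m+D_1(\Omega,\Lambda_m).
\end{equation}
Combining this with Lemma~\ref{lem:coercive} and \eqref{eq:iso}, and rescaling, we obtain the following.

\begin{corollary}[Improved Li--Yau inequality]\label{cor:liyau}
There is $c(n)>0$ such that, for all nonempty $\Omega\in\OO$ and all $m\ge1$,
\[
\frac1m\sum_{k=1}^m\lambda_k(\Omega)\ge\frac n{n+2}\Bigl(\frac m{\LT0n|\Omega|}\Bigr)^{2/n}+c(n)\frac{m^{1/n}}{|\Omega|^{2/n}}.
\]
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
The lower bound on $S_m$ follows from \eqref{eq:legendre2} and Theorem~\ref{thm:value}, which applies because $\gamma_n<1$.

For the upper bound fix $\eps\in(0,1)$ and let $V=(1-\eps)m/\LT0n$. Choose a bounded open set $\omega$ with $|\omega|=V$ and $D_1(\omega)\le d_1(V)+1$, and let $N$ be the number of its eigenvalues below $1$. For every $\mu>0$,
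\[
\LT1nV\mu^{1+n/2}\ge\Tr(-\Delta_\omega-\mu)_-\ge\LT1nV-D_1(\omega)+N(\mu-1).
\]
Divide by $V$, let $m\to\infty$, and then let $\mu\to1$ from either side. This shows that $N/V\to(1+\frac n2)\LT1n=\LT0n$, so $m-N=(\eps+o(1))m$.

Let $Q$ be a cube disjoint from $\omega$ with $\lambda_{m-N}(Q)=1$. By Weyl's law $|Q|=(\eps+o(1))m/\LT0n$. The union satisfies $\lambda_m(\omega\cup Q)=1$. Its dilate $\Omega$ of unit measure therefore has
\[
\Lambda:=\lambda_m(\Omega)=|\omega\cup Q|^{2/n}=(1+o(1))\Lambda_m.
\]
By the case of equality in \eqref{eq:legendre},
\begin{align*}
S_m&\le m\Lambda-\LT1n\Lambda^{1+n/2}+\Lambda\bigl(D_1(\omega)+D_1(Q)\bigr)\\
&\le W_m+\bigl(\sigma_{1,n}|\partial B|+C\eps^\theta+o(1)\bigr)\Lambda_m^{(n+1)/2}.
\end{align*}
Letting $\eps\to0$ proves the expansion. By \eqref{eq:legendre2}, the sets $\Omega_m$ are then asymptotically maximizing for $\gamma=1$ and the sequence $\Lambda_m$, so Theorem~\ref{thm:main}(i) applies.
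\end{proof}

\section{Uniform one-sided two-term asymptotics}\label{sec:asymp}

It remains to prove Proposition~\ref{prop:liminf}. We fix $\gamma>\gamma_n$ throughout. The plan is to replace $D_\gamma$ by a functional with a finite range of interaction, for which sets can be cut and reassembled.

\subsection{Reduction to finite range}

\begin{lemma}\label{lem:bandlimited}
Let $0<\eps<1/4$. There is a nonnegative, nonincreasing function $g$ on $[0,\infty)$ such that $\tau\mapsto g(\tau^2)$ is a Schwartz function on $\R$ with compactly supported Fourier transform, and
\begin{equation}\label{eq:sandwich}
(1-\eps)\inf_{1-\eps\le t\le1}D_\gamma(t\Omega)\le D[g](\Omega)\le D_\gamma(\Omega)\qquad\text{for all }\Omega\in\OO.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\eta\in(0,\frac12)$ with $(1-\eta)^2/(1+\eta)\ge1-\eps$.

\smallskip\noindent\textbf{Step 1: Smoothing.}
Let $\beta=\gamma_n$ and $\alpha>0$. Since $D_\beta\ge0$, identity \eqref{eq:AL} gives $b_{\beta,\gamma}D_{\gamma+\alpha}(\Omega)\le b_{\beta,\gamma+\alpha}D_\gamma(\Omega)$. Expressing $D_{\gamma+\alpha}$ through $D_\gamma$ by \eqref{eq:AL} and \eqref{eq:scaling}, we can write this as
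\[
\int_0^1\rho_\alpha(\mu)D_\gamma(\sqrt\mu\,\Omega)\,d\mu\le D_\gamma(\Omega),\qquad\rho_\alpha(\mu):=\frac{b_{\beta,\gamma}}{b_{\beta,\gamma+\alpha}}\,b_{\gamma,\gamma+\alpha}(1-\mu)^{\alpha-1}\mu^\gamma.
\]
As $\alpha\to0$, the total mass $b_{\beta,\gamma}/b_{\beta,\gamma+\alpha}$ of $\rho_\alpha$ tends to $1$ and concentrates at $\mu=1$. Hence we can find $\alpha$ and $\rho\in C_c^\infty((1-\eps,1))$ with $0\le\rho\le\rho_\alpha$ and $\int\rho\ge1-\eta$. The function
\[
f(\lambda):=\int\rho(\mu)\mu^{-\gamma}(\mu-\lambda)_+^\gamma\,d\mu
\]
is smooth, nonnegative and nonincreasing, and it vanishes for $\lambda\ge1$. It satisfies $D[f](\Omega)=\int\rho(\mu)D_\gamma(\sqrt\mu\,\Omega)\,d\mu$. As $D_\gamma\geq0$, we get
\begin{equation}\label{eq:sandwichf}
(1-\eta)\inf_{1-\eps\le t\le1}D_\gamma(t\Omega)\le D[f](\Omega)\le D_\gamma(\Omega).
\end{equation}

\smallskip\noindent\textbf{Step 2: Stability.}
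Averaging \eqref{eq:dom} against $\rho$ gives $D_2(\Omega,\frac12)\le CD[f](\Omega)$. Moreover,
\[
0\le D_2(\Omega,\mu)\le(1+2\mu)^{2+n/2}D_2(\Omega,\tfrac12)\qquad\text{for all }\mu>0.
\]
For $\mu\ge\frac12$ this follows from Lemma~\ref{lem:HS}, and for $\mu\le\frac12$ from $\partial_\mu D_2=2D_1\ge0$. By \eqref{eq:taylor} with $k=2$, every Schwartz function $h$ on $[0,\infty)$ therefore satisfies
\begin{equation}\label{eq:stable}
|D[h](\Omega)|\le CD[f](\Omega)\int_0^\infty|h'''(\mu)|(1+\mu)^{2+n/2}\,d\mu\qquad\text{for all }\Omega\in\OO.
\end{equation}

\smallskip\noindent\textbf{Step 3: Frequency cut-off.}
Let $\psi\ne0$ be a real, even Schwartz function with $\hat\psi$ compactly supported. Put $\phi(\tau)=c\int_\tau^\infty s\psi(s)^2\,ds$, with $c$ chosen so that $\int\phi=1$. Then $\phi$ is an even, nonnegative Schwartz function, it is nonincreasing on $[0,\infty)$, and $\hat\phi$ has compact support. Define $g_L$ by
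\[
g_L(\tau^2)=\int_\R L\phi(Ls)f((\tau-s)^2)\,ds.
\]
A convolution of two symmetric decreasing functions is symmetric decreasing, so $g_L$ is nonnegative and nonincreasing. As $L\to\infty$, $g_L(\tau^2)\to f(\tau^2)$ in the Schwartz space. Differentiation in $\lambda=\tau^2$ is the operator $(2\tau)^{-1}\partial_\tau$, which acts continuously on even Schwartz functions. Thus the integral in \eqref{eq:stable} with $h=g_L-f$ tends to zero.

For $L$ large we obtain $|D[g_L]-D[f]|\le\eta D[f]$ on all of $\OO$. By \eqref{eq:sandwichf}, the function $g=g_L/(1+\eta)$ has the required properties.
\end{proof}

From now on we fix $\eps$ and $g$ as in Lemma~\ref{lem:bandlimited} and write $F:=D[g]$. Note that $F\ge0$ on $\OO$. Choose $T>1$ such that the Fourier transform of $g(\tau^2)$ is supported in $[1-T,T-1]$.

Let $\Omega$ be any open set, possibly of infinite measure. We have
\[
0\le g(\lambda)\le C_g\int_0^\infty t^{n-1}e^{-t}e^{-t\lambda}\,dt,
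\]
and the Dirichlet heat kernel is at most $(4\pi t)^{-n/2}$. Hence the measure $S\mapsto\Tr(\one_Sg(-\Delta_\Omega)\one_S)$ has a density $\varrho_\Omega$ with $0\le\varrho_\Omega\le C_g\one_\Omega$. We define the \emph{energy density}
\[
e_\Omega:=\ell(g)\one_\Omega-\varrho_\Omega.
\]
It is covariant under rigid motions, $e_{\R^n}=0$, and $F(\Omega)=\int e_\Omega$ for $\Omega\in\OO$.

\begin{lemma}\label{lem:local}
Let $\Omega,\Omega'\subset\R^n$ be open.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|e_\Omega|\le C_g\one_\Omega$.
\item $e_\Omega(x)=e_{\Omega'}(x)$ for almost every $x$ such that $\Omega\cap B_T(x)=\Omega'\cap B_T(x)$.
\item If $\Omega\subset\Omega'\in\OO$, then $F(\Omega')\le F(\Omega)+\ell(g)|\Omega'\setminus\Omega|$.
\item If $\Omega^c$ is bounded, then $\int e_\Omega\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) was shown above. Part (c) follows from domain monotonicity, since $g$ is nonincreasing.

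For (b), let $x$ be such a point and let $\varphi\in C_c^\infty(\Omega\cap B_1(x))$. Finite speed of propagation holds for the Dirichlet Laplacian on any open set (see, for instance, \cite{Sikora}). So for $|t|\le T-1$ the function $u(t)=\cos(t\sqrt{-\Delta_\Omega})\varphi$ is supported in a fixed compact subset of $B_T(x)$. Multiplication by a function in $C_c^\infty(B_T(x))$ maps each of $H^1_0(\Omega)$ and $H^1_0(\Omega')$ into the other. Hence $u$ is also a finite energy solution of the Dirichlet wave equation in $\Omega'$, and by uniqueness $u(t)=\cos(t\sqrt{-\Delta_{\Omega'}})\varphi$. Fourier inversion gives $g(-\Delta_\Omega)\varphi=g(-\Delta_{\Omega'})\varphi$. Thus $e_\Omega=e_{\Omega'}$ almost everywhere in $B_1(x)$, and countably many such balls cover the set of points in question.

For (d), take a cube $Q$ of side $s>2T$ which contains $\Omega^c$ at distance more than $T$ from $\partial Q$. By (b), $e_\Omega=0$ outside $Q$. Divide an open cube of side $Ns$ into $N^n$ translates of $Q$, and remove from each the corresponding translate of $\Omega^c$. By (a) and (b) the resulting set $\Omega_N$ satisfies
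\[
0\le F(\Omega_N)=N^n\int e_\Omega+O(N^{n-1}).
\]
The claim follows as $N\to\infty$.
\end{proof}

\subsection{The cell problem}
A \emph{cell} is a triple $(Q,H,\omega)$ consisting of an open cube $Q$ of side $s>2T$, a half-space $H$ bisecting $Q$, and an open set $\omega$ such that
\[
\omega\sd H\subset\{x\in Q:\dist(x,\partial Q)\ge T\}.
\]
Its \emph{energy} is $s^{1-n}\int_Qe_\omega$. Let $\kappa$ be the infimum of the energies of all cells. Since a cell can be rotated, it can be used to pave the boundary of any large polytope. This gives lower bounds on $\kappa$.

\begin{lemma}\label{lem:cell}
We have $\kappa\ge0$ and $\kappa\ge(1-\eps)\shi-C\eps^\theta$, where $C$ depends only on $\gamma$ and $n$. If $\gamma\ge3/2$, then $\kappa\ge\frac14(1-\eps)^n\LT\gamma{n-1}$.
\end{lemma}

\begin{proof}
Fix a cell of side $s$ and energy $a$. Let $P$ be a bounded open convex polytope and let $R$ be large. On each facet of $RP$ lay a single grid layer of congruent copies of the cell, placed so that $H$ becomes the half-space of that facet containing $RP$. Keep only the cubes whose centres lie on the facet at distance more than $2(\sqrt n\,s+T)$ from the hyperplanes of all other facets. These cubes are disjoint, and their number is $s^{1-n}|\partial P|R^{n-1}+O(R^{n-2})$.

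Let $\Omega_R$ be the bounded open set which equals the corresponding copy of $\omega$ in each of these cubes and equals $RP$ elsewhere. By Lemma~\ref{lem:local}(b), each cube contributes $as^{n-1}$ to $F(\Omega_R)$. Outside the cubes $e_{\Omega_R}=e_{RP}$, and there this density vanishes except within a bounded distance of the $(n-2)$-dimensional faces. Hence, as $R\to\infty$,
\begin{equation}\label{eq:pave}
F(\Omega_R)=a|\partial P|R^{n-1}+O(R^{n-2}),\qquad|\Omega_R|=|P|R^n+O(R^{n-1}).
\end{equation}
In particular $a\ge0$.

Choose $P\subset B$ with $1-\eps<|P|<1$. By convexity $|\partial P|\le|\partial B|$. For large $R$ and all $t\in[1-\eps,1]$ we have $0\le R^n-|t\Omega_R|\le(n+1)\eps R^n$. So \eqref{eq:addcube} and \eqref{eq:sandwich} give
\[
d_\gamma(R^n)\le(1-\eps)^{-1}F(\Omega_R)+C\eps^\theta R^{n-1}.
\]
This holds for every large $R$. By \eqref{eq:pave} we obtain $\shi\le(1-\eps)^{-1}a+C\eps^\theta$, as claimed.

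Now let $\gamma\ge3/2$ and $\gamma'=\gamma+(n-1)/2$. For $l>0$ put
\[
q(l):=\int_0^\infty\Bigl(1-\frac{\pi^2y^2}{l^2}\Bigr)_+^{\gamma'}dy-\sum_{k\ge1}\Bigl(1-\frac{\pi^2k^2}{l^2}\Bigr)_+^{\gamma'}.
\]
Then $q\ge0$ because the integrand is nonincreasing, and $q(l)\to\frac12$ as $l\to\infty$ by the trapezoidal rule. The integral equals $\LT{\gamma'}1l$, and $\LT\gamma{n-1}\LT{\gamma'}1=\LT\gamma n$. Thus Lemma~\ref{lem:slice} says that
\[
D_\gamma(\Omega)\ge\LT\gamma{n-1}\int_{\R^{n-1}}\sum_Iq(|I|)\,dx'.
\]
Take $P=(0,1)^{n-1}\times(0,\eta)$. The set $\Omega_R$ contains all points of $RP$ at distance more than $\sqrt n\,s$ from $\partial(RP)$. Keeping only the intervals which pass through this smaller box, we get, uniformly in $t\in[1-\eps,1]$,
\[
D_\gamma(t\Omega_R)\ge\bigl(\tfrac12-o(1)\bigr)\LT\gamma{n-1}(tR)^{n-1}.
\]
By \eqref{eq:sandwich} and \eqref{eq:pave}, $a|\partial P|\ge\frac12(1-\eps)^n\LT\gamma{n-1}$. Finally, $|\partial P|\to2$ as $\eta\to0$.
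\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition~\ref{prop:liminf}]
We shall show that
\begin{equation}\label{eq:goal}
\liminf_{j\to\infty}R_j^{1-n}F(R_jE_j)\ge\kappa\Per(E)+(1-\eps)^n\slo\,|\partial B|(1-|E|)^\theta.
\end{equation}
Since $D_\gamma\ge F$, the proposition then follows from Lemma~\ref{lem:cell} by letting $\eps\to0$.

In this proof $C$ may also depend on $g$, $T$ and $\Per(E)$, but not on $j$ or on the parameter $\delta$ below. We work in rescaled variables. For an open set $A$ put
\[
r:=T/R_j,\qquad e^j_A(x):=R_j\,e_{R_jA}(R_jx),
\]
and for $A\in\OO$ put $F_j(A):=\int e^j_A=R_j^{1-n}F(R_jA)$. Lemma~\ref{lem:local} holds for $e^j$ and $F_j$ with $r$ in place of $T$, and with the constants in (a) and (c) replaced by $C/r$.

\smallskip\noindent\textbf{Step 1: Choosing where to cut.}
Fix $0<\delta<1/4$ and take $G,Q_i,H_i,s_i$ from Lemma~\ref{lem:approx}. The compact set
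\[
\Sigma:=\partial G\setminus\bigcup_iQ_i(1-3\delta)
\]
satisfies $\HH(\Sigma)\le C\delta$. By Lemma~\ref{lem:approx}(c) its Minkowski content equals its Hausdorff measure \cite[Theorem~3.2.39]{Federer}. Hence, for large $j$,
\begin{equation}\label{eq:Sigma}
|\Sigma^{3r}|\le C\delta r.
\end{equation}

For large $j$ and all $t\in(1-2\delta,1-\delta)$, the layer $(\partial Q_i(t))^{4r}$ lies in $Q_i\setminus Q_i(1-3\delta)$. A given point belongs to $(\partial Q_i(t))^{3r}$ for a set of $t$ of measure at most $12r/s_i$. Also $|(E_j\sd G)\cap Q_i|\le C\delta^2s_i^n$ for large $j$, by Lemma~\ref{lem:approx}(a). Averaging over $t$, we find cubes $Q_i'=Q_i(t_i)$, with $t_i\in(1-2\delta,1-\delta)$ depending on $j$, such that
\begin{equation}\label{eq:layer}
|(E_j\sd G)\cap(\partial Q_i')^{3r}|\le C\delta rs_i^{n-1},\qquad\partial G\cap(\partial Q_i')^{4r}\subset\Sigma.
\end{equation}
Let $K:=\Sigma\cup\bigcup_i\partial Q_i'$. By \eqref{eq:Sigma} and \eqref{eq:layer},
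\begin{equation}\label{eq:K}
|(E_j\sd G)\cap K^{3r}|\le C\delta r,\qquad K^{3r}\cap(\partial G)^r\subset\Sigma^{3r}.
\end{equation}

\smallskip\noindent\textbf{Step 2: Modifying $E_j$ near $K$.}
Put
\[
\tilde E:=E_j\cup(G\cap K^{2r}),\qquad W:=\overline{K^{2r}}\setminus G,\qquad E':=\tilde E\setminus W.
\]
The set $E'$ is open. It equals $G$ in $K^{2r}$ and equals $E_j$ outside $K^{3r}$. By Lemma~\ref{lem:local}(c) and \eqref{eq:K}, $F_j(\tilde E)\le F_j(E_j)+C\delta$.

The densities of $\tilde E$ and $E'$ agree outside $W^r$, and both vanish outside $\tilde E$. A point of $G\cap W^r$ is within distance $r$ of $\partial G$, so
\[
\tilde E\cap W^r\subset\bigl((E_j\setminus G)\cap K^{3r}\bigr)\cup\bigl(K^{3r}\cap(\partial G)^r\bigr).
\]
By \eqref{eq:K} and \eqref{eq:Sigma} this set has measure at most $C\delta r$. Lemma~\ref{lem:local}(a) now gives
\begin{equation}\label{eq:surgery}
F_j(E')\le F_j(E_j)+C\delta.
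\end{equation}

Up to a null set, $\R^n$ is the disjoint union of the cubes $Q_i'$ and the two open sets
\[
U_+:=G\setminus\bigcup_i\overline{Q_i'},\qquad U_-:=(\R^n\setminus\overline G)\setminus\bigcup_i\overline{Q_i'}.
\]
Note that $\partial U_\pm\subset K$. We bound the energy of $E'$ in each of these regions.

\smallskip\noindent\textbf{Step 3: The cubes.}
In $(\partial Q_i')^{2r}$ the set $E'$ coincides with $H_i$. Hence $\omega_i:=(E'\cap Q_i')\cup(H_i\setminus Q_i')$ is open and agrees with $E'$ in $(Q_i')^r$. For large $j$ the dilate of $(Q_i',H_i,\omega_i)$ by $R_j$ is a cell. By Lemma~\ref{lem:local}(b) and Lemma~\ref{lem:approx}(b),
\begin{equation}\label{eq:cubes}
\sum_i\int_{Q_i'}e^j_{E'}=\sum_i\int_{Q_i'}e^j_{\omega_i}\ge\kappa\sum_i(t_is_i)^{n-1}\ge\kappa\Per(E)-C\delta.
\end{equation}

\smallskip\noindent\textbf{Step 4: The interior and the exterior.}
Define the open sets
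\[
\omega_+:=E'\cup(\R^n\setminus\overline{U_+}),\qquad\omega_-:=E'\cap U_-.
\]
We claim that
\begin{equation}\label{eq:claim}
e^j_{\omega_\pm}(x)=\one_{U_\pm}(x)\,e^j_{E'}(x)\qquad\text{for almost every }x\notin\Sigma^r.
\end{equation}
Let $x\notin\Sigma^r$. We apply Lemma~\ref{lem:local}(b) in each of three cases.

If $B_r(x)\subset U_\pm$, then $\omega_\pm=E'$ in $B_r(x)$, and \eqref{eq:claim} holds.

If $B_r(x)$ is disjoint from $\overline{U_\pm}$, then it is contained in $\omega_+$, respectively disjoint from $\omega_-$. Both sides of \eqref{eq:claim} vanish.

Otherwise $B_r(x)$ meets $\partial U_\pm$. As it does not meet $\Sigma$, it meets some $\partial Q_i'$, and so lies in $(\partial Q_i')^{2r}$. Thus $E'=G$ in $B_r(x)$, and by \eqref{eq:layer} the ball does not meet $\partial G$. For the upper sign the ball meets $U_+\subset G$, so it lies in $G$, and hence in $E'\subset\omega_+$. For the lower sign it meets $U_-$, so it is disjoint from $G$, and hence from $E'\supset\omega_-$. Again both sides vanish, which proves \eqref{eq:claim}.

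By \eqref{eq:claim}, \eqref{eq:Sigma} and Lemma~\ref{lem:local}(a),
\begin{equation}\label{eq:rest}
\int_{U_+\cup U_-}e^j_{E'}\ge\int e^j_{\omega_+}+F_j(\omega_-)-C\delta\ge F_j(\omega_-)-C\delta.
\end{equation}
The last step uses Lemma~\ref{lem:local}(d), which applies because $\omega_+$ has bounded complement.

Outside a ball independent of $j$, the set $\omega_-$ coincides with $E_j$. Therefore $\liminf_j|\omega_-|\ge1-|E|$. If $|E|<1$, then \eqref{eq:sandwich} and the definition of $\slo$ give
\begin{equation}\label{eq:escape}
\liminf_{j\to\infty}F_j(\omega_-)\ge(1-\eps)^n\slo\,|\partial B|(1-|E|)^\theta.
\end{equation}
If $|E|=1$, the same inequality holds because $F\ge0$.

Combining \eqref{eq:surgery}, \eqref{eq:cubes}, \eqref{eq:rest} and \eqref{eq:escape}, we obtain \eqref{eq:goal} up to an error $C\delta$. Since $\delta$ was arbitrary, the proof is complete.
\end{proof}

\end{document}
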